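\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\nn{{\mathbb N}}
\def\TT{{\mathbb T}}
\def\cd{{\mathcal D}}
\def\cf{{\mathcal F}}
\def\ci{{\mathcal I}}
\def\cj{{\mathcal J}}
\def\cm{{\mathcal M}}
\def\ct{{\mathcal T}}
\def\fc{{\mathfrak c}}
\def\ez{\epsilon}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\wh{\widehat}
\def\vol{\mathop{\rm vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Coefficient Multipliers of Hardy Spaces on Polydiscs
\footnotetext{{\it 2020 Mathematics Subject Classification}.
Primary 42B30; Secondary 32A35, 42B15, 47B35, 11B30.
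\endgraf{\it Key words and phrases.} product space, Hardy space,
coefficient multiplier, Hankel matrix, Carleson measure,
arithmetic progression.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.} In this paper, we determine the coefficient
multipliers from the Hardy space $H^1(\TT^n)$ to $\ell^1$ for every $n$.
They are the sequences satisfying the rectangular version of the
condition found by C. Fefferman for $n=1$. Thus, although product BMO
cannot be tested on rectangles, no condition involving general open sets
is needed here. It follows that Nehari's theorem, which is false on
$\TT^n$ for $n\ge2$, holds in all dimensions for Hankel matrices with
nonnegative entries. The proof is based on an $L^p$ estimate for sums of
nonnegative positive definite polynomials, which we derive from the
quasi-polynomial Bogolyubov--Ruzsa lemma.
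\end{minipage}
\end{center}

\section{Introduction}\label{s1}

The size of the Taylor coefficients of functions in $H^1$ has been
studied since the inequalities of Hardy and Paley. In one variable the
final answer is due to C. Fefferman: a sequence
$\{\lambda_j\}_{j\ge0}$ multiplies $H^1(\TT)$ into $\ell^1$ if and only if
\begin{equation}\label{e1.1}
\sup_{N\ge1}\sum_{l\ge1}\bigg(\sum_{lN\le j<(l+1)N}|\lambda_j|\bigg)^2<\infty.
\end{equation}
Proofs were given by Sledd and Stegenga \cite{ss}, by Szarek and
Wolniewicz \cite{sw} and, in terms of Hankel matrices, by Bonsall
\cite{bo}. Vector-valued versions were studied by Blasco and
Pe{\l}czy\'nski \cite{bp}. More recently, Tang \cite{ta} extended the
theorem to anisotropic Hardy spaces and Rzeszut \cite{rz} to Hardy
martingales. All these settings have one parameter.

On the bidisc, Oberlin \cite{ob} described the multipliers from $H^1$ to
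$\ell^2$; see also Pawlewicz \cite{pa} for multipliers on product Hardy
spaces. We have not found the analogue of Fefferman's theorem for
polydiscs in the literature. The obstacle is that \eqref{e1.1} comes from
testing on intervals. By Carleson's counterexample \cite{ca}, rectangles
do not suffice to test membership in the dual of the product Hardy space,
whose description by Chang and R. Fefferman \cite{cf} involves arbitrary
open sets. Hankel matrices give no way around this. Indeed, Limani,
Perfekt and Rydhe \cite{lpr} and Ma, Lu and Zu \cite{mlz} have just
shown that a bounded Hankel matrix in two or more variables need not have
a bounded symbol.

Our purpose is to show that Fefferman's theorem nevertheless holds on
every polydisc. Two definitions are needed for the statements. Let
$\TT\equiv\rr/\zz$, $\nn\equiv\{1,2,\dots\}$,
$\zz_+\equiv\nn\cup\{0\}$ and $e_\xi(x)\equiv e^{2\pi i\xi\cdot x}$.
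The space $H^1(\TT^n)$ consists of those $f\in L^1(\TT^n)$ whose spectrum
lies in $\zz_+^n$.

\begin{defn}\label{d1.1}
Let $\cj_1$ be the family of one-point subsets of $\zz_+$ and, for
$N\ge2$, let $\cj_N\equiv\{[lN,(l+1)N)\cap\zz:\ l\in\nn\}$. For a
sequence $\lambda=\{\lambda_\xi\}_{\xi\in\zz_+^n}$, put
$$\|\lambda\|_F\equiv\sup_{N_1,\dots,N_n\in\nn}
\bigg\{\sum_{J\in\cj_{N_1}\times\cdots\times\cj_{N_n}}
\bigg(\sum_{\xi\in J}|\lambda_\xi|\bigg)^2\bigg\}^{1/2}.$$
\end{defn}

We order $\zz_+^n$ coordinatewise. For $a\in\zz_+^n$, let
$$Q_a\equiv\{\xi\in\rr^n:\ |\xi_i|\le2^{a_i-1},\ i=1,\dots,n\}.$$
For a trigonometric polynomial $g$ and $E\subset\rr^n$, we write
$\wh g(E)\equiv\sum_{\xi\in E\cap\zz^n}\wh g(\xi)$.

\begin{defn}\label{d1.2}
A family $u=\{u_k\}_{k\in\zz_+^n}$ of trigonometric polynomials on
$\TT^n$ is called a {\it positive system of height $N$} if $u_k\ge0$,
$\wh u_k\ge0$, the spectrum of $u_k$ lies in $Q_k$, and $u_k=0$ unless
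$k\in[0,N]^n$. Its {\it sum} is $U\equiv\sum_ku_k$, and its
{\it rectangle constant} is
$$[u]\equiv\sup_{a\in\zz_+^n}\sum_{k\ge a}\wh u_k(Q_a).$$
\end{defn}

The main results are as follows. Theorem \ref{t1.1} contains most of the
work; its point is that the constant does not depend on the height.
Theorem \ref{t1.2} extends the theorems of Fefferman and Bonsall to any
number of parameters.

\begin{thm}\label{t1.1}
Let $n\in\nn$ and $p\in[1,\infty)$. There is a constant $C$, depending
only on $n$ and $p$, such that every positive system $u$ on $\TT^n$
satisfies
$$\int_{\TT^n}U^p\le C[u]^{p-1}\int_{\TT^n}U.$$
\end{thm}

\begin{thm}\label{t1.2}
Let $n\in\nn$. For a complex sequence
$\lambda=\{\lambda_\xi\}_{\xi\in\zz_+^n}$, the following are equivalent:

{\rm(i)} $\|\lambda\|_F<\infty$;

{\rm(ii)} $\sum_\xi|\lambda_\xi\wh f(\xi)|\le C_\lambda\|f\|_1$ for some
$C_\lambda$ and all $f\in H^1(\TT^n)$;

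{\rm(iii)} some $b\in L^\infty(\TT^n)$ has $\wh b(\xi)=|\lambda_\xi|$ for
all $\xi\in\zz_+^n$;

{\rm(iv)} the Hankel matrix $(|\lambda_{\xi+\eta}|)_{\xi,\eta}$ is
bounded on $\ell^2(\zz_+^n)$.

\noindent The best $C_\lambda$, the least $\|b\|_\infty$ and the norm of
the matrix are comparable to $\|\lambda\|_F$, with constants depending
only on $n$.
\end{thm}

\begin{rem}\label{r1.1}
For $n=1$, condition (i) is \eqref{e1.1}. For $n\ge2$, the implication
from (iv) to (iii) becomes false if $|\lambda|$ is replaced by $\lambda$
in both; see \cite{lpr,mlz}. The proof below also depends on the
arithmetic of the frequency group: Proposition \ref{p2.1} and Lemma
\ref{l2.5} use that $\zz^n$ is torsion free.
\end{rem}

Section \ref{s2} contains the notation and auxiliary results. Theorem
\ref{t1.1} is proved in Section \ref{s3} and Theorem \ref{t1.2} in
Section \ref{s4}. Both proofs pass from a system to the squares of the
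Littlewood--Paley pieces of its sum. This is in the spirit of Cotlar's
argument \cite{co} and of the sweep studied by Blasco and Pott
\cite{bpo}, and it reduces the problem to improving the trivial $L^2$
estimate by a small power. We obtain the improvement without Journ\'e's
covering lemma. Instead, as in the work of Green and Sanders \cite{gs} on
functions of small algebra norm, we describe level sets by means of the
Balog--Szemer\'edi--Gowers theorem and a Freiman-type theorem, here that
of Sanders \cite{sa}. A progression of small rank has few essential
scales. Together with random hashing \cite{cw}, this replaces a supremum
over arbitrarily many scales by a maximum over few Haar series; see Lemma
\ref{l3.5}. In Section \ref{s4} we use the duality argument of \cite{cf}
and mixed square-maximal functions as in \cite{mptt}.

We close the introduction with some conventions. The letter $C$ stands for
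constants depending only on $n$ and, in Section \ref{s3}, on a fixed
exponent $r$, and $X\ls Y$ means $X\le CY$. Integrals are over $\TT^n$
unless indicated. We write $|E|$ for measure, $\#E$ for cardinality and
$\chi_E$ for the indicator. For $a,b\in\zz_+^n$ and $j\in\zz_+$, the
operations $a\vee b$ (maximum), $a\wedge b$ (minimum), $a+j$ and
$(a-j)_+$ act on each coordinate, and $|a|\equiv a_1+\cdots+a_n$. For a
finite set $X$, $jX$ is the $j$-fold sumset.

\section{Preliminaries}\label{s2}

The {\it level} $\ell(\xi)$ of $\xi\in\zz^n$ is the least $a$ with
$\xi\in Q_a$. Let $D_a\equiv\{\xi\in\zz^n:\ \ell(\xi)=a\}$ and
$P_ag\equiv\sum_{\xi\in D_a}\wh g(\xi)e_\xi$. We use freely the
Littlewood--Paley inequalities for $\{P_a\}$ in $L^p$, $1<p<\infty$, and
the Fefferman--Stein vector-valued inequality for the strong maximal
operator $\cm$.

Let $F_a\ge0$ be the Fej\'er kernel with
$\wh F_a(\xi)=\prod_i(1-2^{-a_i}|\xi_i|)_+$. Then $\wh F_a\ge2^{-n}$ on
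$Q_a$, the spectrum of $F_a$ lies in $Q_{a+1}$, and that of
$F_{(a-1)_+}$ lies in $Q_a$.

\begin{lem}\label{l2.1}
{\rm(i)} If $g\ge0$ and $\wh g\ge0$, then
$\wh g(z+Q_{a+1})\ls\wh g(Q_a)$ for all $z\in\zz^n$ and $a\in\zz_+^n$.

{\rm(ii)} For a positive system $u$ and $j\in\zz_+$,
$\sum_{k\ge a}\wh u_k(Q_{a+j})\le(j+1)^n[u]$.
\end{lem}

\begin{proof}
Part (i) is Wiener's classical argument. With $a'\equiv(a-1)_+$,
$$\wh g(z+Q_{a'})\le2^n\int gF_{a'}e_{-z}\le2^n\int gF_{a'}\le2^n\wh g(Q_a),$$
and $Q_{a+1}\cap\zz^n$ is covered by boundedly many integer translates of
$Q_{a'}$. For (ii), group the $k$ by the value of $b\equiv k\wedge(a+j)$
and note that $\wh u_k(Q_{a+j})=\wh u_k(Q_b)$.
\end{proof}

If $u$ is a positive system of height $N$, its {\it derived system} $u'$
is given by $u'_{a+1}\equiv(P_aU)^2$, the other members being zero. It is
a positive system of height $N+1$.

\begin{lem}\label{l2.2}
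Suppose that $\int V^2\le A[v]\int V$ for every positive system $v$ of
height $N+2$, where $V$ is its sum. Then $[u']\ls A[u]^2$ for every
positive system $u$ of height $N$.
\end{lem}

\begin{proof}
Fix $m\in\zz_+^n$ and let $f\equiv2^{-|m|}F_m$, so that
$\wh f(Q_{m+1})=1$. Put $v_{k+2}\equiv fu_k$ for $k\ge m$, the other
members being zero. Given $a$, let $m'\equiv m\vee(a-2)_+$. By Lemma
\ref{l2.1}(ii),
$$\sum_{k\ge a}\wh v_k(Q_a)\le\sum_{k\ge m'}\wh u_k(Q_{m'+3})\ls[u],\qquad
\int V\le2^{-|m|}\sum_{k\ge m}\wh u_k(Q_{m+1})\ls2^{-|m|}[u].$$
Now $\wh{f^2}\gs2^{-|m|}$ on $Q_m$, and $P_aU=P_a\sum_{k\ge m}u_k$ for
$a\ge m$. Since all Fourier coefficients are nonnegative,
$$\sum_{a\ge m}\wh{(P_aU)^2}(Q_m)\ls2^{|m|}\int V^2\ls A[u]^2.$$
Lemma \ref{l2.1}(i) allows us to replace $Q_m$ by $Q_{m+1}$, and the
lemma follows.
\end{proof}

\begin{lem}\label{l2.3}
Let $0\le x_N\le(N+1)^n$ and $x_N\le K(2+x_{N+j})^\theta$ for all $N$,
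where $K>0$, $j\in\nn$ and $\theta\in(0,1)$. Then $\{x_N\}$ is bounded in
terms of $K$ and $\theta$.
\end{lem}

\begin{proof}
The numbers $y_N\equiv\log(2+x_N)$ satisfy
$y_N\le\log(2+K)+\theta y_{N+j}$. Iterate, noting that
$\theta^ly_{N+lj}\to0$ as $l\to\infty$.
\end{proof}

Next, fix a translate of the dyadic grid of $\TT^n$. Let $\cd_a$ be the
set of its rectangles with sides $2^{-a_1},\dots,2^{-a_n}$, let $E_a$ be
the corresponding conditional expectation, and put
$\cm_dg\equiv\sup_a|E_ag|$ and
$\Delta_a\equiv\bigotimes_i(E_{a_i}-E_{a_i-1})$, where $E_{-1}\equiv0$.
The range of $\Delta_a$ is spanned by the real Haar functions $h_I$,
indexed by the pairs $I=(a,R)$ with $R\in\cd_{(a-1)_+}$ and normalized by
$|h_I|=\chi_R$. We write $a=a(I)$ and $R=R_I$. Note that $E_kh_I=h_I$ if
$a(I)\le k$, and $E_kh_I=0$ otherwise.

Given real numbers $c_I$ and a finite set $\cf$ of indices, put
$$g_\cf\equiv\sum_{I\in\cf}c_Ih_I,\qquad
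S_\cf\equiv\bigg(\sum_{I\in\cf}c_I^2\chi_{R_I}\bigg)^{1/2}.$$
We call $\cf$ {\it $\delta$-thin} if there are sets $R_I'\subset R_I$
with $|R_I'|\ge|R_I|/(2n)$ and $\sum_{I\in\cf}c_I^2\chi_{R_I'}\le\delta$.
Subsets of $\delta$-thin sets are $\delta$-thin. The next lemma is a form
of the John--Nirenberg inequality.

\begin{lem}\label{l2.4}
There is $C_0=C_0(n)$ such that, for $\delta$-thin $\cf$ and $p\ge4$,
$$\|\cm_dg_\cf\|_p^p\le(C_0p^{2n})^p\delta^{p/2-1}\|g_\cf\|_2^2.$$
\end{lem}

\begin{proof}
Let $w\equiv\sum_{I\in\cf}c_I^2\chi_{R_I'}$. For $\varphi\ge0$ we have
$\int S_\cf^2\varphi\le2n\int w\cm_d\varphi$. By duality and Doob's
inequality, $\|S_\cf\|_p^2\le2n(p/2)^n\|w\|_{p/2}$. Moreover,
$\int w^{p/2}\le\delta^{p/2-1}\|g_\cf\|_2^2$. Finally, Doob's inequality
and Burkholder's Hilbert-valued square function inequality \cite{bu},
applied in each variable, give
$\|\cm_dg_\cf\|_p\le2^n(p-1)^n\|S_\cf\|_p$.
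\end{proof}

We turn to the arithmetic tools.

\begin{defn}\label{d2.1}
A {\it centered progression} of rank $d$ is a set $M=\phi(B\cap\zz^d)$,
where $B=\prod_{j=1}^d[-L_j,L_j]$ with $L_j\in\nn$, and
$\phi:\rr^d\to\rr^n$ is linear, maps $\zz^d$ into $\zz^n$ and is
injective on $B\cap\zz^d$. The set $\{0\}$ has rank $0$. The {\it bump}
of $M$ is $\beta\equiv(\#M)^{-2}(\sum_{\xi\in M}e_\xi)^2$.
\end{defn}

Clearly $0\le\beta\le1$, $\sigma\equiv\int\beta=1/\#M$,
$0\le\wh\beta\le\sigma$, and the spectrum of $\beta$ is
$M+M=\phi(2B\cap\zz^d)$. Each point of $B\cap\zz^d$ is a sum of two such
points in at least $2^{-d}\#M$ ways. Hence, for every set $E$,
\begin{equation}\label{e2.1}
\wh\beta(E)\ge2^{-d}\sigma\,\#\{y\in B\cap\zz^d:\ \phi(y)\in E\}.
\end{equation}

\begin{prop}\label{p2.1}
Let $K\ge2$, and let $X\subset\zz^n$ be finite and nonempty with
$\|\sum_{\xi\in X}e_\xi\|_4^4\ge(\#X)^3/K$. Then there are $X'\subset X$
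and a centered progression $M\subset4X'-4X'$ of rank at most $C\log^6K$
such that, with $K_1\equiv\exp(C\log^7K)$,
$$\#X'\ge\#X/K_1,\qquad\#M\ge\#X/K_1,\qquad\#(X'+M)\le K_1\#X.$$
\end{prop}

\begin{proof}
The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{tv} gives
$X'\subset X$ with $\#X'\ge K^{-C}\#X$ and $\#(X'+X')\le K^C\#X'$. By
Sanders' theorem \cite[Theorem 1.1]{sa}, $2X'-2X'$ contains a proper
coset progression $M'$ of dimension $d\le C\log^6K$ and size at least
$\exp(-C\log^7K)\#X'$. Since $\zz^n$ has no nontrivial finite subgroup,
$M'$ is a proper generalized arithmetic progression. Shortening each side
by at most one point and translating, we get a centered progression
$M\subset M'-M'$ with $\#M\ge2^{-d}\#M'$. The last estimate is the
Pl\"unnecke--Ruzsa inequality for $5X'-4X'$; see \cite[Section 6.5]{tv}.
\end{proof}

The following lemma says that, if a bump has frequencies at many levels,
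then its spectral mass grows exponentially just above a join of these
levels.

\begin{lem}\label{l2.5}
Let $d,j\in\nn$, and let $M$ be a centered progression of rank at most
$d$, with bump $\beta$. Suppose that $\ct\subset\ell(M+M)$ and
$\#\ct>[(d+1)(j+1)]^n$. Then there are $m^1,\dots,m^n\in\ct$ such that,
with $b\equiv m^1\vee\cdots\vee m^n$ and $X_b\equiv(M+M)\cap Q_b$,
$$\wh\beta(Q_{b+j})\ge2^j(Cd)^{-Cd}\sigma\,\#(nX_b).$$
\end{lem}

\begin{proof}
We first recall two standard facts. Let $K$ be a symmetric convex body in
a space of dimension $\nu$, and let $\Lambda$ be a lattice of covolume
$1$ in it. Then
\begin{equation}\label{e2.2}
2^{-\nu}\vol K\le\#(K\cap\Lambda)\le(1+\nu)^\nu\vol K,
\end{equation}
the second inequality under the assumption that $K\cap\Lambda$ spans the
space. Indeed, some translate of $K/2$ contains at least $\vol(K/2)$
lattice points, and their differences lie in $K$. If $K\cap\Lambda$
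contains a basis of the space, then $\nu K$ contains the parallelepiped
which it spans, and hence a fundamental domain. The translates of this
domain by $K\cap\Lambda$ are disjoint and lie in $(1+\nu)K$.

Some coordinate $m_i$ takes more than $(d+1)(j+1)$ values on $\ct$.
Choose values $s_0<\cdots<s_{d+1}$ among them with $s_{l+1}-s_l\ge j+1$.
Let $b^l$ be the join of $\{m\in\ct:\ m_i\le s_l\}$. It is a join of $n$
elements of $\ct$, and $b^l_i=s_l$. The linear spans $W_l$ of the integer
points of $2B\cap\phi^{-1}(Q_{b^l})$ increase with $l$ and have dimension
at most $d$. Thus $W_l=W_{l+1}\equiv W$ for some $l$. Put $b\equiv b^l$
and
$$K\equiv W\cap2B\cap\phi^{-1}(Q_b),\qquad
K'\equiv W\cap2B\cap\phi^{-1}(Q_{b+j}).$$

Since $s_{l+1}$ is the $i$th coordinate of an element of $\ct$, there is
$y\in W\cap2B$ with $|\phi_i(y)|>2^{s_{l+1}-2}\ge2^{b_i+j-1}$. Hence
$\nu\equiv\dim W\ge1$, and a multiple $y'\in K'$ of $y$ is mapped to the
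boundary of $Q_{b+j}$. So there is a linear functional $\psi$ on $W$ with
$|\psi|\le1$ on $K$ and $\psi(y')=2^j$. The body $K'$ contains the double
cone with base $K\cap\ker\psi$ and vertices $\pm y'$. By Brunn's theorem,
this base is the largest of the parallel sections of $K$. Therefore
$\vol K'\ge2^j\nu^{-1}\vol K$.

Let $\Lambda$ be the lattice of integer points of $W$, with the volume
normalized accordingly. By \eqref{e2.1}, and by \eqref{e2.2} for $K'/2$,
we have $\wh\beta(Q_{b+j})\ge8^{-d}\sigma\vol K'$. On the other hand,
$nX_b\subset\phi(nK\cap\Lambda)$, so \eqref{e2.2} gives
$\#(nX_b)\le[n(1+d)]^d\vol K$. These three inequalities prove the lemma.
\end{proof}

\section{Proof of Theorem \ref{t1.1}}\label{s3}

Fix an integer $r\ge3n$. Let $A_N$ be the least constant such that
$\int U^{2r}\le(A_N[u])^{2r-1}\int U$ for all positive systems of height
$N$. The sequence $\{A_N\}$ is nondecreasing, and $A_N\le(N+1)^n$ because
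$\|u_k\|_\infty\le[u]$. By H\"older's inequality, such systems satisfy
\begin{equation}\label{e3.1}
\int U^p\le(A_N[u])^{p-1}\int U,\qquad1\le p\le2r.
\end{equation}
We shall improve the case $p=2$.

\begin{prop}\label{p3.1}
Let $u$ be a positive system of height $N$, and let $A\equiv2+A_{N+5}$.
Then $\int U^2\ls A^{1-1/(8n)}[u]\int U$.
\end{prop}

Until this is proved, we fix such a system with $[u]=1$ and put
$\mu\equiv\int U$. Only the $u_k$ with $k\ge a$ contribute to $P_aU$.
From this, Lemma \ref{l2.2} and \eqref{e3.1}, we get
\begin{equation}\label{e3.2}
\|P_aU\|_\infty=\wh U(D_a)\le1,\qquad[u']\ls A.
\end{equation}

The average of $\Delta_a$ over all translates of the grid is the Fourier
multiplier with symbol $\|\Delta_ae_\xi\|_2^2$. This symbol is $\gs1$ on
$D_a$. Indeed, in one variable and for $a\ge1$ it equals
$t^{-2}\sin^4t$, where $t=\pi2^{-a}|\xi|\in(\pi/4,\pi/2]$. We may
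therefore fix a grid for which
\begin{equation}\label{e3.3}
\int U^2\ls\sum_a\sum_{k\ge a}\int u_k\,\Delta_aP_aU
=\sum_k\int u_k\sum_{a(I)\le k}c_Ih_I.
\end{equation}
Here the $c_I$ are defined by $\Delta_aP_aU=\sum_{a(I)=a}c_Ih_I$. Thus
$|c_I|$ is at most the mean of $|P_{a(I)}U|$ over $R_I$, and in
particular $|c_I|\le1$. Let $S\equiv(\sum_Ic_I^2\chi_{R_I})^{1/2}$. The
vector-valued maximal inequality, the Littlewood--Paley inequality and
\eqref{e3.1} yield
\begin{equation}\label{e3.4}
\int S^p\ls A^{p-1}\mu,\qquad p\in\{2,4,6,2n\}.
\end{equation}

Now fix $\ez\in\{2^{-1},2^{-2},\dots\}$, and put
$$\ci\equiv\{I:\ \ez<|c_I|\le2\ez\},\qquad L\equiv A/\ez\ge4.$$
We write $X\la Y$ if $X\le\exp(C\log^CL)Y$, and $X\approx Y$ if
$X\la Y\la X$. These bounds involve $N$ only through $L$. Our first lemma
groups the indices in $\ci$ into packets modelled on bumps.

\begin{lem}\label{l3.1}
There are disjoint sets $\pi\subset\ci$, called packets, with the
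following properties. All $I\in\pi$ have the same $a(I)\equiv a(\pi)$.
To each $\pi$ is attached a centered progression
$M_\pi\subset Q_{a(\pi)+4}$ of rank at most $d$, where
$1\le d\le C\log^CL$. If $\beta_\pi$ is its bump,
$\sigma_\pi\equiv\int\beta_\pi$ and
$\Gamma_\pi\equiv\bigcup_{I\in\pi}R_I$, then:

{\rm(i)} the $R_I$ with $I\in\ci$ in no packet cover a set of measure at
most $L^{-10}\mu$;

{\rm(ii)} $|\Gamma_\pi\cap\Gamma_{\pi'}|\le K_0\int\beta_\pi\beta_{\pi'}$
for all $\pi,\pi'$, where $1\le K_0\la1$;

{\rm(iii)} $v_k\equiv\sum_{a(\pi)+5=k}\beta_\pi$ defines a positive
system of height $N+5$ with $[v]\la1$ and $\sum_\pi\sigma_\pi\la\mu$.
\end{lem}

\begin{proof}
Fix $a$, and let $G\equiv(P_aU)^2$ and $\gamma\equiv\int G$. By
\eqref{e3.2}, $G\le1$ and $\wh G(\zz^n)\le1$; also
$0\le\wh G\le\gamma$. We select packets with $a(\pi)=a$ one at a time.
Let $\Gamma$ be the union of the $R_I$, where $I\in\ci$ and $a(I)=a$,
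which have not yet been used. We stop when $|\Gamma|\le L^{-11}\gamma$.
This gives (i), since $\sum_a\|P_aU\|_2^2\le A\mu$.

Suppose that $|\Gamma|>L^{-11}\gamma$. The rectangles are disjoint and
$G$ has mean at least $\ez^2$ on each of them. Hence
$|\Gamma|\le\gamma/\ez^2$ and
$$\ez^2|\Gamma|\le\sum_\xi\wh G(\xi)|\wh\chi_\Gamma(\xi)|.$$
Let $\kappa\equiv L^{-11}\ez^6/64$, and let $X\subset Q_{a+1}$ be the set
where both $|\wh\chi_\Gamma|\ge\ez^2|\Gamma|/4$ and
$\wh G\ge\kappa\gamma$. The frequencies violating the first condition
contribute at most $\ez^2|\Gamma|/4$ to the sum. At most
$16/(\ez^4|\Gamma|)$ frequencies satisfy it, and those among them which
violate the second contribute at most
$16\kappa\gamma/\ez^4\le\ez^2|\Gamma|/4$. Each term is at most
$\gamma|\Gamma|$, so $\ez^2/2\le\gamma\#X\le1/\kappa$. Moreover,
$$\kappa\gamma\#X\le\wh G(X)\le\|G\|_{4/3}\Big\|\sum_{\xi\in X}e_\xi\Big\|_4
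\le\gamma^{3/4}\Big\|\sum_{\xi\in X}e_\xi\Big\|_4.$$
Thus Proposition \ref{p2.1} applies with $K=L^C$. We obtain $X'$ and
$M\subset Q_{a+4}$, with bump $\beta$, and
$\sigma\approx\gamma\approx|\Gamma|$.

If $Y=M\cap(z+Q_m)$ with $z\in\zz^n$, then, by Lemma \ref{l2.1}(i),
$$\#X'\,\#Y=\sum_{\zeta\in X'+M}\#(X'\cap(\zeta-Y))
\ls\#(X'+M)\frac{\wh G(Q_m)}{\kappa\gamma}.$$
Since $\wh\beta(Q_m)\le\sigma\max_z\#(M\cap(z+Q_m))$, it follows that
\begin{equation}\label{e3.5}
\wh\beta(Q_m)\la\wh G(Q_m)\qquad\mbox{for all }m\in\zz_+^n.
\end{equation}

The same count with $Y=M$ gives a point $\zeta$ with
$\#(X'\cap(\zeta+M))\ga\#M$. By \eqref{e2.1},
$\wh{\beta^2}\ge8^{-d}\sigma$ on $M$. So
$f\equiv\chi_\Gamma*(e_\zeta\beta^2)$ satisfies $\|f\|_2^2\ga\sigma^3$
and $\|f\|_1\la\sigma^2$, whence $\|f\|_\infty\ga\sigma$. This means that
there are $x_0\in\TT^n$ and $\rho\in(0,1)$ with $\rho\ga1$ and
$$\int_\Gamma\beta^2(x-x_0)\,dx\ge2\rho\sigma.$$
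The set where $\beta(x-x_0)<\rho$ contributes at most $\rho\sigma$. Hence
$\Gamma'\equiv\{x\in\Gamma:\ \beta(x-x_0)\ge\rho\}$ has measure at least
$\rho\sigma$. Let $\pi$ consist of the unused indices whose rectangles
meet $\Gamma'$, and let $M_\pi\equiv M$.

Since $|\Gamma_\pi|\ga\gamma$, the selection stops after $\la1$ steps.
Therefore $\sum_\pi\sigma_\pi\la\int U^2\la\mu$, while \eqref{e3.5},
Lemma \ref{l2.1}(i) and \eqref{e3.2} give $[v]\la[u']\la1$. This is (iii).

By Bernstein's inequality, $|\partial_i\beta|\ls2^{a_i}$. So the mean of
$\beta(\cdot-x_0)$ over $R_I$ is $\gs\rho^{n+1}$ for $I\in\pi$.
Consequently $\chi_{\Gamma_\pi}\la\beta_\pi*\nu_\pi$, where $\nu_\pi$ is
the uniform probability measure on $x_0+R_I-R_I$, a set independent of
$I\in\pi$. As $\wh\beta_\pi\ge0$ and $|\wh\nu_\pi|\le1$, Parseval's
identity gives (ii).
\end{proof}

Let $V\equiv\sum_\pi\beta_\pi$. By \eqref{e3.1} and Lemma
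\ref{l3.1}(iii),
\begin{equation}\label{e3.6}
\int V^p\la\mu,\qquad1\le p\le2r.
\end{equation}
Put $w(\pi,t)\equiv\sum_{\xi\in D_t}\wh\beta_\pi(\xi)\wh V(\xi)$ for
$t\in\zz_+^n$. We next show that a packet interacts with the others at
few levels.

\begin{lem}\label{l3.2}
There are sets $T_\pi\subset\{t\in\zz_+^n:\ t\le a(\pi)+5\}$ with
$\#T_\pi\le C\log^CL$ and
$$\sum_\pi\sum_{t\notin T_\pi}w(\pi,t)\le K_0^{-1}L^{-10}\mu.$$
\end{lem}

\begin{proof}
For $\eta\in\{2^{-1},2^{-2},\dots\}$, let
$j\equiv(4n+4)\log_2(1/\eta)$ and
$$T_\pi(\eta)\equiv\{t:\ w(\pi,t)\ge\eta\sigma_\pi\}\subset\ell(M_\pi+M_\pi).$$
Call $\pi$ {\it $\eta$-exceptional} if $\#T_\pi(\eta)>[(d+1)(j+1)]^n$.
Put
$$\omega_b\equiv\sum_{m^1\vee\cdots\vee m^n=b}\|P_{m^1}V\cdots P_{m^n}V\|_2^2.$$
By the Littlewood--Paley inequality and \eqref{e3.6},
$\sum_b\omega_b\ls\int V^{2n}\la\mu$.

Let $\pi$ be $\eta$-exceptional, and take $m^1,\dots,m^n$, $b$ and $X_b$
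from Lemma \ref{l2.5}. Then $b\le a(\pi)+5$. Since
$\wh\beta_\pi\le\sigma_\pi$, we have $\wh V(X_b\cap D_{m^i})\ge\eta$ for
each $i$. So the Fourier coefficients of $\prod_iP_{m^i}V$ have sum at
least $\eta^n$ over $nX_b$, and $\omega_b\ge\eta^{2n}/\#(nX_b)$ by the
Cauchy--Schwarz inequality. Lemma \ref{l2.5} now gives
$$\sigma_\pi\la2^{-j}\eta^{-2n}\omega_b\,\wh\beta_\pi(Q_{b+j}).$$
Summing by means of Lemma \ref{l2.1}(ii), we find that the $\sigma_\pi$
of the $\eta$-exceptional packets have sum
$\la2^{-j}(j+1)^n\eta^{-2n}\mu\ls\eta^2\mu$. By the Cauchy--Schwarz
inequality and \eqref{e3.6},
\begin{equation}\label{e3.7}
\sum_{\pi\ \eta\mbox{\scriptsize-exceptional}}\ \sum_tw(\pi,t)
=\sum_{\pi\ \eta\mbox{\scriptsize-exceptional}}\int\beta_\pi V
\la(\eta^2\mu)^{1/2}\Big(\int V^3\Big)^{1/2}\la\eta\mu.
\end{equation}
For the other packets, the terms with
$\eta\sigma_\pi\le w(\pi,t)<2\eta\sigma_\pi$ have sum
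$\la\eta(j+1)^n\mu\ls\eta^{1/2}\mu$. None of the implied factors depends
on $\eta$.

Let $T_\pi\equiv\emptyset$ if $\pi$ is $\eta_0$-exceptional, and
$T_\pi\equiv T_\pi(\eta_0)$ otherwise. Summing the last two estimates
over $\eta\le\eta_0$ shows that the sum in the lemma is
$\la\eta_0^{1/2}\mu$. It remains to choose $\eta_0$ small enough, which
is possible with $1/\eta_0\la1$.
\end{proof}

We call the elements of $T_\pi$ {\it labels}. From now on, we add to each
$T_\pi$ one {\it private} label belonging to no other packet. Thus
$\#T_\pi\le q$, where $q\le C\log^CL$. The following lemma allows two
overlapping packets to compare integers through a short list attached to
a common label.

\begin{lem}\label{l3.3}
Let sets $H_\pi\subset\zz$ with $\#H_\pi\le K\la1$ be given. Then there
are sets $G_t\subset\zz$, one for each label, with $\#G_t\la1$, and a set
$Z\subset\TT^n$ with $|Z|\le3L^{-10}\mu$, for which the following holds.
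If $x\in(\Gamma_\pi\cap\Gamma_{\pi'})\setminus Z$, $s\in H_\pi$,
$s'\in H_{\pi'}$ and $s\le s'$, then $G_t\cap[s,s']\ne\emptyset$ for some
$t\in T_\pi\cap T_{\pi'}$.
\end{lem}

\begin{proof}
For the private label $t$ of $\pi$, take $G_t\equiv H_\pi$. This deals
with the case $\pi=\pi'$. For $t\in\zz_+^n$, let $\rho_t$ be the measure
on $\zz$ obtained by placing the mass $\wh\beta_\pi(Q_t)$ at each point
of $H_\pi$, for every $\pi$ with $t\in T_\pi$. Its total mass is at most
$K[v]$. Let $\kappa>0$. Selecting points from left to right, we find a
set $G_t$ of at most $K[v]/\kappa$ integers such that every interval of
$\zz$ disjoint from $G_t$ has $\rho_t$-measure at most $\kappa$.

Call a pair $\pi\ne\pi'$ {\it bad} if there are $s\in H_\pi$ and
$s'\in H_{\pi'}$ with $s\le s'$ such that $[s,s']$ misses $G_t$ for all
$t\in T_\pi\cap T_{\pi'}$. Let $Z$ be the union of
$\Gamma_\pi\cap\Gamma_{\pi'}$ over the bad pairs. By Lemma
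\ref{l3.1}(ii),
$$|Z|\le K_0\sum_{(\pi,\pi')\ {\rm bad}}\ \sum_{t\in\zz_+^n}\
\sum_{\xi\in D_t}\wh\beta_\pi(\xi)\wh\beta_{\pi'}(\xi).$$
By Lemma \ref{l3.2}, the terms with $t\notin T_\pi\cap T_{\pi'}$
contribute at most $2L^{-10}\mu$. In the other terms, the inner sum is at
most $\sigma_\pi\wh\beta_{\pi'}(Q_t)$. For fixed $\pi$ and $t$, the set
$H_{\pi'}$ must meet one of the at most $K$ maximal intervals of
$\zz\setminus G_t$ which meet $H_\pi$. So these terms contribute at most
$K_0qK\kappa\sum_\pi\sigma_\pi$. This is at most $L^{-10}\mu$ for a
suitable $\kappa\ga1$.
\end{proof}

Set
$$\delta\equiv A^2L^{-1/(2n)}.$$
We now give each index a stopping time in each direction.

\begin{lem}\label{l3.4}
There are $\tau(I)\in(\zz_+\cup\{\infty\})^n$ with $\tau(I)\ge a(I)$,
for $I\in\ci$, and sets $\Omega_m\subset\TT^n$, for $m\in\zz_+^n$, such
that:

{\rm(i)} $\{I\in\ci:\ a_i(I)\le s<\tau_i(I)\}$ is $\delta$-thin for all
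$i$ and $s$;

{\rm(ii)} $|R_I\cap\Omega_m|\ge|R_I|/2$ whenever $\tau(I)=m\in\zz_+^n$;

{\rm(iii)} $\sum_m|\Omega_m|\le\delta^{-n}\int S^{2n}$.
\end{lem}

\begin{proof}
Call $\cf\subset\ci$ {\it dense} if
$|R_I\cap\{S_\cf^2\le\delta\}|<|R_I|/(2n)$ for all $I\in\cf$. A union of
dense sets is dense. A set with no nonempty dense subset is
$\delta$-thin. Indeed, it can be enumerated as $I_1,I_2,\dots$ so that
$$R_{I_l}'\equiv R_{I_l}\cap\{S^2_{\{I_l,I_{l+1},\dots\}}\le\delta\}$$
has measure at least $|R_{I_l}|/(2n)$. Considering the first $l$ with
$x\in R_{I_l}'$, we see that
$\sum_lc_{I_l}^2\chi_{R_{I_l}'}(x)\le\delta$.

Fix $i$. For $s=0,1,\dots$ in turn, consider the indices of $\ci$ with
$a_i(I)\le s$ which have not yet been removed. Remove their largest dense
subset $\cf_{i,s}$, and put $\tau_i(I)\equiv s$ on it. If $I$ is never
removed, put $\tau_i(I)\equiv\infty$. What remains at stage $s$ has no
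nonempty dense subset, which proves (i). Let
$\Omega_m\equiv\bigcap_i\{S^2_{\cf_{i,m_i}}>\delta\}$. Then (ii) follows
from density. For fixed $i$ the sets $\cf_{i,s}$ are disjoint, so
$\sum_m\chi_{\Omega_m}\le(S^2/\delta)^n$, and (iii) follows.
\end{proof}

By Lemma \ref{l2.4}, the indices not yet stopped at a fixed scale have a
sum of size about $\delta^{1/2}$. The key lemma makes this uniform in the
scale, at the cost of postponing the stopping times.

\begin{lem}\label{l3.5}
There are $\tau^*(I)\in(\zz_+\cup\{\infty\})^n$ with
$\tau^*(I)\ge\tau(I)$, for $I\in\ci$, and a set $Z$ with
$|Z|\ls L^{-10}\mu$, such that for all $x\notin Z$ and $k\in\zz_+^n$,
\begin{equation}\label{e3.8}
\bigg|\sum_{I\in\ci:\ a(I)\le k,\ \tau^*(I)\not\le k}c_Ih_I(x)\bigg|
\ls\delta^{1/2}\log^CL.
\end{equation}
\end{lem}

\begin{proof}
We divide the proof into three steps.

{\it Step 1: lists and colors.} Apply Lemma \ref{l3.3} with
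$H^0_\pi\equiv\{a_1(\pi),\dots,a_n(\pi)\}$ to get sets $G^0_t$. Apply it
again with $H^1_\pi\equiv\bigcup_{t\in T_\pi}G^0_t$ to get sets $G^1_t$.
For $I\in\pi$, let $\tau_i^*(I)$ be the least element of
$H^1_\pi\cup\{\infty\}$ which is at least $\tau_i(I)$. For $I$ in no
packet, let $\tau^*(I)\equiv\tau(I)$. We put into $Z$ both exceptional
sets, and also the set in Lemma \ref{l3.1}(i).

Let $T(x)\equiv\bigcup\{T_\pi:\ x\in\Gamma_\pi\}$, so that
$\#T(x)\le q\ez^{-2}S(x)^2$. Color the labels independently and uniformly
with $K$ colors. By \eqref{e3.4}, the set of $x$ for which two labels in
$T(x)$ have the same color has expected measure
$\ls K^{-1}q^2\ez^{-4}A^3\mu$. We fix $K\le L^C$ and a coloring for which
this measure is at most $L^{-10}\mu$, and add the set to $Z$.

{\it Step 2: codes.} A {\it code} $\fc$ is a set of at most $2nq$ colors,
each carrying $2n$ integers $\varrho_i^\nu$, where $1\le i\le n$,
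$\nu\in\{0,1\}$ and $0\le\varrho_i^\nu\le\max_t\#G^\nu_t$. The number of
codes is $\la1$.

Fix a code. If the color of a label $t$ occurs in it, let $s_i^\nu(t)$ be
the $\varrho_i^\nu$th smallest element of $G^\nu_t$, where
$\varrho_i^\nu$ is the integer carried by that color. If there is no such
element, or the color does not occur, let $s_i^\nu(t)\equiv-\infty$. For
each packet $\pi$ and $I\in\pi$, look for a pair $(i,t)$ with
$t\in T_\pi$ and
\begin{align}
&a_i(I)\le s_i^0(t)<\tau_i(I),\label{e3.9}\\
&s_i^1(t')<\tau_i^*(I)\quad\mbox{for all }t'\in T_\pi.\label{e3.10}
\end{align}
If there is one, take the first in a fixed order and put $I$ into the set
$\cf(\fc,i,t)$.

For a fixed code these sets are disjoint. Each is $\delta$-thin by
\eqref{e3.9} and Lemma \ref{l3.4}(i). By Lemma \ref{l2.4} and Chebyshev's
inequality,
\begin{equation}\label{e3.11}
\cm_dg_{\cf(\fc,i,t)}\le2C_0p^{2n}\delta^{1/2}\qquad\mbox{for all }\fc,\ i,\ t
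\end{equation}
outside a set of measure $\la2^{-p}\delta^{-1}\int S^2\la2^{-p}\mu$.
Choose $p\le C\log^CL$ so that this measure is at most $L^{-10}\mu$, and
add the set to $Z$.

{\it Step 3: the code of $(x,k)$.} Let $x\notin Z$ and $k\in\zz_+^n$. For
each $i$ and $\nu$, consider the largest element not exceeding $k_i$ of
$\bigcup\{H^\nu_\pi:\ x\in\Gamma_\pi\}$. If it exists, choose a packet
$\pi_i^\nu$ with $x\in\Gamma_{\pi_i^\nu}$ which contributes it. Let
$T\subset T(x)$ be the union of the sets $T_{\pi_i^\nu}$, so that
$\#T\le2nq$. Let $\fc$ consist of the colors of the labels $t\in T$, with
the integers $\varrho_i^\nu\equiv\#\{s\in G^\nu_t:\ s\le k_i\}$. The
coloring is injective on $T(x)$. Hence, with $\max\emptyset=-\infty$,
$$s_i^\nu(t)=\max\{s\in G^\nu_t:\ s\le k_i\}\ \mbox{ for }t\in T,\qquad
s_i^\nu(t)=-\infty\ \mbox{ for }t\in T(x)\setminus T.$$
Lemma \ref{l3.3}, applied to the pair $\pi,\pi_i^\nu$, now gives the
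following:
\begin{equation}\label{e3.12}
\begin{gathered}
\mbox{if }x\in\Gamma_\pi,\ s\in H^\nu_\pi\mbox{ and }s\le k_i,\\
\mbox{then }s\le s_i^\nu(t)\le k_i\mbox{ for some }t\in T_\pi\cap T.
\end{gathered}
\end{equation}

Let $I\in\ci$ satisfy $x\in R_I$ and $a(I)\le k$, and let $\pi$ be its
packet. If $k_i<\tau_i^*(I)$, then \eqref{e3.10} holds. If
$\tau_i^*(I)\le k_i$, then it fails, by \eqref{e3.12} with $\nu=1$ and
$s=\tau_i^*(I)$. Suppose that $k_i<\tau_i^*(I)$. By \eqref{e3.12} with
$\nu=0$ and $s=a_i(I)$, some $t\in T_\pi$ has
$a_i(I)\le s_i^0(t)<\tau_i^*(I)$. Since $s_i^0(t)\in H^1_\pi$, the
definition of $\tau_i^*(I)$ forces $s_i^0(t)<\tau_i(I)$, so \eqref{e3.9}
holds too.

Thus $I$ lies in one of the sets $\cf(\fc,i,t)$ if and only if
$\tau^*(I)\not\le k$, and then $t\in T$. The sum in \eqref{e3.8}
therefore equals
$$\sum_{i=1}^n\sum_{t\in T}E_kg_{\cf(\fc,i,t)}(x),$$
and \eqref{e3.8} follows from \eqref{e3.11}.
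\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.1}]
Write the contribution of $\ci$ to the right side of \eqref{e3.3} as
${\rm I}_1+{\rm I}_2$, where ${\rm I}_1$ collects the terms with
$\tau^*(I)\le k$ and ${\rm I}_2$ the others.

In one variable,
$\|\Delta_ae_\xi\|_\infty\ls\min\{2^{-a}|\xi|,2^a/|\xi|\}$ for
$\xi\ne0$, and $\Delta_ae_0=0$ for $a\ge1$. Hence
$\sum_{a\le m}\|\Delta_ae_\xi\|_\infty\ls2^{-j}$, where $j\in\zz_+$ is
least with $\xi\in Q_{m+j}$. By Lemma \ref{l2.1}(ii),
$$\sum_{k\ge m}\sum_{a\le m}\|\Delta_au_k\|_\infty\ls\sum_j2^{-j}(j+1)^n\ls1.$$
In ${\rm I}_1$ we have $a(I)\le\tau(I)\le k$ and
$|\int u_kh_I|\le\|\Delta_{a(I)}u_k\|_\infty|R_I|$. The rectangles with
given $a(I)=a$ and $\tau(I)=m$ are disjoint, so their total measure is at
most $2|\Omega_m|$. From Lemma \ref{l3.4}(iii) and \eqref{e3.4}, we
obtain
$$|{\rm I}_1|\ls\ez\sum_m|\Omega_m|\ls\ez\delta^{-n}A^{2n-1}\mu=L^{-1/2}\mu.$$

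For ${\rm I}_2$ we use $u_k\ge0$ and Lemma \ref{l3.5}. On $Z$, the left
side of \eqref{e3.8} is at most $S^2/\ez$. By H\"older's inequality,
\eqref{e3.1} and \eqref{e3.4},
\begin{align*}
|{\rm I}_2|&\ls\mu\delta^{1/2}\log^CL+\ez^{-1}|Z|^{1/2}\|U\|_6\|S\|_6^2\\
&\ls\big(AL^{-1/(4n)}\log^CL+\ez^{-1}L^{-5}A^{5/2}\big)\mu
\ls AL^{-1/(8n)}\mu.
\end{align*}
Summing over $\ez$, that is, over $L\in\{2A,4A,\dots\}$, gives
$\int U^2\ls A^{1-1/(8n)}\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
Let $u$ have height $N$ and $[u]=1$. Put $A\equiv2+A_{N+7}$ and
$\theta\equiv1/(8n)$. Proposition \ref{p3.1} and Lemma \ref{l2.2} give
$\int U^2\ls A^{1-\theta}\int U$ and $[u']\ls A^{1-\theta}$. By the
Littlewood--Paley inequality, and by \eqref{e3.1} for $u'$,
$$\int U^{2r}\ls\int\Big(\sum_ku'_k\Big)^r\le(A[u'])^{r-1}\int U^2
\ls A^{2r-1-r\theta}\int U.$$
Hence $A_N\ls(2+A_{N+7})^{1-\theta/2}$, and $\{A_N\}$ is bounded by Lemma
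\ref{l2.3}. Since $r$ may be arbitrarily large, \eqref{e3.1} proves
Theorem \ref{t1.1}.
\end{proof}

\section{Proof of Theorem \ref{t1.2}}\label{s4}

We first turn Theorem \ref{t1.1} into a Carleson embedding. For a
positive system $u$, let $\|u\|_*$ be the norm on $\ell^2(\zz^n)$ of the
matrix
$$K_u(\xi,\eta)\equiv\sum_{k\ge\ell(\xi)\vee\ell(\eta)}\wh u_k(\xi-\eta).$$
Given functions $f_k$, let $f_k^*(x)$ be the supremum of $|f_k|$ over the
rectangle of $\cd_k$ containing $x$. If $f_k$ has spectrum in $Q_{k+2}$,
then Peetre's maximal inequality \cite[Section 1.3]{tr}, after a dilation
of each variable, gives
\begin{equation}\label{e4.1}
f_k^*\ls[\cm(|f_k|^{1/2})]^2\le\cm f_k.
\end{equation}
The next lemma is the duality argument of Chang and Fefferman \cite{cf},
in the form we need.

\begin{lem}\label{l4.1}
Let $u$ be a positive system, and let $b_k,f_k$ be trigonometric
polynomials with $|\wh{|b_k|^2}|\le\wh u_k$. Then
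$$\sum_k\int|b_kf_k|\ls\|u\|_*^{1/2}
\bigg\|\Big(\sum_k(f_k^*)^2\Big)^{1/2}\bigg\|_1.$$
\end{lem}

\begin{proof}
Let $\Omega$ be measurable. The function $F_{(k-1)_+}*\chi_\Omega$ has
spectrum in $Q_k$, and it is $\gs1$ on each $R\in\cd_k$ contained in
$\Omega$. Therefore
\begin{equation}\label{e4.2}
\sum_k\sum_{R\in\cd_k,\,R\subset\Omega}\int_R|b_k|^2
\ls\sum_{\xi,\eta}K_u(\xi,\eta)|\wh\chi_\Omega(\xi)\wh\chi_\Omega(\eta)|
\le\|u\|_*|\Omega|.
\end{equation}
Let $\Theta\equiv(\sum_k(f_k^*)^2)^{1/2}$, $O_j\equiv\{\Theta>2^j\}$ and
$O_j'\equiv\{\cm_d\chi_{O_j}>1/2\}$, so that $|O_j'|\ls|O_j|$. We may
assume that $\Theta\in L^1$. Each pair $(k,R)$ with $R\in\cd_k$ and
$f_k^*\ne0$ on $R$ belongs to exactly one class ${\mathcal R}_j$, defined
by $|R\cap O_j|>|R|/2\ge|R\cap O_{j+1}|$. Such an $R$ lies in $O_j'$, and
$$\sum_{(k,R)\in{\mathcal R}_j}\int_R|f_k|^2
\le2\int_{O_j'\setminus O_{j+1}}\Theta^2\ls4^j|O_j|.$$
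By \eqref{e4.2} and the Cauchy--Schwarz inequality, ${\mathcal R}_j$
contributes $\ls\|u\|_*^{1/2}2^j|O_j|$. Now sum over $j\in\zz$.
\end{proof}

\begin{lem}\label{l4.2}
Every positive system satisfies $\|u\|_*\ls[u]$.
\end{lem}

\begin{proof}
We use induction on $n$. For $n=0$ a system is a single nonnegative
number and there is nothing to prove. Let $A_N^*$ be the best constant
for systems of height $N$ on $\TT^n$. Since
$\|u\|_*\le\sum_k\wh u_k(Q_k)$, we have $A_N^*\le(N+1)^n$. Let $u$ have
height $N$ and $[u]=1$. We estimate
$\sum K_u(\xi,\eta)\varphi(\xi)\psi(\eta)$ for finitely supported
nonnegative unit vectors $\varphi,\psi$. Each pair $(\xi,\eta)$ falls
under one of two cases.

{\it Case (i).} $|\ell_i(\xi)-\ell_i(\eta)|\le1$ for some $i$, say
$i=1$. For $j\in\zz_+$, put
$$v^j_{k'}(x')\equiv\sum_{k_1\ge j}\int_\TT u_{(k_1,k')}(x_1,x')F_{j+1}(x_1)\,dx_1.$$
This is a positive system on $\TT^{n-1}$, and $[v^j]\le3^n$ by Lemma
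\ref{l2.1}(ii). Consider the pairs with $\ell_1(\xi)\vee\ell_1(\eta)=j$.
For them, $\wh F_{j+1}(\xi_1-\eta_1)\ge1/2$. Fixing $\xi_1-\eta_1$ and
applying the Cauchy--Schwarz inequality in $\xi_1$, we bound their
contribution by $2\|v^j\|_*\|\varphi_j\|_2\|\psi_j\|_2$. Here
$\varphi_j,\psi_j$ are the restrictions of $\varphi,\psi$ to
$\{j-1\le\ell_1\le j\}$. By the induction hypothesis, the sum over $j$ is
$\ls1$.

{\it Case (ii).} For some $J\subset\{1,\dots,n\}$, we have
$\ell_i(\xi)\ge\ell_i(\eta)+2$ for $i\in J$ and
$\ell_i(\eta)\ge\ell_i(\xi)+2$ for $i$ in the complement $J'$. Let
$a\equiv\ell(\xi)\vee\ell(\eta)$. Then $\ell(\xi-\eta)=a+\alpha$ with
$\alpha\in\{-1,0,1\}^n$, and $K_u(\xi,\eta)\le\wh U(\xi-\eta)$. Fix $J$
and $\alpha$. Writing $a_J\equiv(a_i)_{i\in J}$, put
$$\Phi_{a_J}\equiv\sum_{\ell(\xi)_J=a_J}\varphi(\xi)e_\xi,\qquad
\Psi_{a_{J'}}\equiv\sum_{\ell(\eta)_{J'}=a_{J'}}\psi(\eta)e_\eta.$$
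All Fourier coefficients are nonnegative, so these pairs contribute at
most
$$4^n\sum_{a\ge(2,\dots,2)}\int|P_{a+\alpha}U|\,|F_a*\Phi_{a_J}|\,|F_a*\Psi_{a_{J'}}|.$$
Apply Lemma \ref{l4.1} to $u'$, with $k=a+\alpha+1$ and
$b_k=P_{a+\alpha}U$. Using \eqref{e4.1} for each of the last two factors,
together with $|F_a*g|\ls\cm g$, we obtain the bound
$$C\|u'\|_*^{1/2}
\bigg\|\Big(\sum_{a_J}(\cm\cm\Phi_{a_J})^2\Big)^{1/2}\bigg\|_2
\bigg\|\Big(\sum_{a_{J'}}(\cm\cm\Psi_{a_{J'}})^2\Big)^{1/2}\bigg\|_2
\ls\|u'\|_*^{1/2}.$$

By Theorem \ref{t1.1} and Lemma \ref{l2.2}, $[u']\ls1$, and so
$\|u'\|_*\ls A_{N+1}^*$. The two cases together give
$A_N^*\ls(2+A_{N+1}^*)^{1/2}$. Lemma \ref{l2.3} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
We first show that (i) implies (ii). We may assume that $\lambda$ is
finitely supported, and we extend it by zero to $\zz^n$. The functions
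$$u_k\equiv\bigg|\sum_{\xi\in D_k}|\lambda_\xi|e_\xi\bigg|^2$$
form a positive system, since differences of points of $Q_k\cap\zz_+^n$
lie in $Q_k$. Given $a$, let $N_i\equiv\max\{1,2^{a_i-2}\}$. Every
$\xi\in\zz_+^n$ with $\ell(\xi)\ge a$ lies in a box of
$\cj_{N_1}\times\cdots\times\cj_{N_n}$. If two such points differ by an
element of $Q_a$, then their boxes are at most two steps apart in each
direction. By the Cauchy--Schwarz inequality,
$[u]\le5^n\|\lambda\|_F^2$.

Let $\vartheta$ be smooth, supported in $(1/8,1)$ and equal to $1$ on
$[1/4,1/2]$. Put $\vartheta_0\equiv\chi_{\{0\}}$ and
$\vartheta_j\equiv\vartheta(2^{-j}\cdot)$ for $j\in\nn$. For
$f\in H^1(\TT^n)$, define $f_k$ by
$\wh f_k(\xi)\equiv\wh f(\xi)\prod_i\vartheta_{k_i}(\xi_i)$. The
multipliers $\sum_j\pm\vartheta_j$ satisfy Mikhlin's condition uniformly,
so they are uniformly bounded on $H^1(\TT)$; see \cite{st}. Applying them
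in each variable and using Khintchine's inequality, we get
$\|(\sum_k|f_k|^2)^{1/2}\|_1\ls\|f\|_1$. By \eqref{e4.1} and the
boundedness of $\cm$ on $L^2(\ell^4)$, the same holds with $f_k^*$ in
place of $f_k$.

Choose unimodular $z_\xi$ with $\wh f(\xi)=z_\xi|\wh f(\xi)|$, and let
$b_k\equiv\sum_{\xi\in D_k}z_\xi|\lambda_\xi|e_\xi$. Then
$|\wh{|b_k|^2}|\le\wh u_k$, and Lemmas \ref{l4.1} and \ref{l4.2} give
$$\sum_\xi|\lambda_\xi\wh f(\xi)|=\sum_k\int f_k\overline{b_k}
\ls[u]^{1/2}\|f\|_1\ls\|\lambda\|_F\|f\|_1.$$

That (ii) implies (iii), with $\|b\|_\infty\le C_\lambda$, follows from
the Hahn--Banach theorem. If (iii) holds, then the Hankel form in (iv) is
$$(x,y)\mapsto\int b\Big(\sum_\xi x_\xi e_{-\xi}\Big)
\Big(\sum_\eta y_\eta e_{-\eta}\Big),$$
so its norm is at most $\|b\|_\infty$.

Finally, assume (iv), and let $H$ be the norm of the matrix. Fix
$N_1,\dots,N_n$ and finitely many numbers $c_J\ge0$, where
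$J\in\cj_{N_1}\times\cdots\times\cj_{N_n}$. Let
$J_0\equiv\zz^n\cap\prod_i[0,N_i)$. The sets $J-J_0$ lie in $\zz_+^n$,
have at most $2^n\#J_0$ points each, and overlap at most $2^n$ times. Put
$x\equiv\sum_Jc_J\chi_{J-J_0}$ and $y\equiv\chi_{J_0}/\#J_0$. Then
$x*y\ge c_J$ on $J$, and hence
$$\sum_Jc_J\sum_{\xi\in J}|\lambda_\xi|\le H\|x\|_2\|y\|_2
\le2^nH\Big(\sum_Jc_J^2\Big)^{1/2}.$$
Thus $\|\lambda\|_F\le2^nH$, and Theorem \ref{t1.2} is proved.
\end{proof}

\end{document}
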